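\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[colorlinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\let\eps=\varepsilon
\newcommand{\CC}{\mathbb{C}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{Linear response across the Mandelbrot set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The measure of maximal entropy $\mu_c$ of $z^d+c$ depends smoothly on $c$ where the family is stable, and it is known to be H\"older continuous across the bifurcation locus. We prove that it has linear response at \emph{every} parameter if and only if $d\le7$. In these degrees the potential of $\mu_c$ is continuously differentiable in $L^1_{\rm loc}$, and we compute its derivative. For the quadratic family, averages of $C^2$ observables are of class $C^{1,1/2}$ on the whole parameter plane, and the exponent $1/2$ is optimal.
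\end{abstract}
\maketitle

\section{Introduction}

A complex polynomial of degree $d\ge2$ has a unique invariant probability measure of maximal entropy \cite{Ly,Ma}. This measure describes the distribution of backward orbits, and it is the harmonic measure of the Julia set \cite{Br}. Given a family $f_c$ of polynomials, with measures $\mu_c$, we say that \emph{linear response} holds at a parameter if
\[
c\longmapsto\int\varphi\dd\mu_c
\]
is differentiable there, in the real sense, for every smooth observable $\varphi$.

The linear response problem was posed for physical measures and solved for uniformly hyperbolic attractors by Ruelle \cite{R97}. Much of the later work asks whether linear response survives bifurcations (see the survey \cite{B14}). It does for certain partially hyperbolic systems \cite{Do}. For piecewise expanding and smooth unimodal maps, on the other hand, it fails along perturbations which move the critical value across topological classes \cite{B07,BS,BBS}. Bahsoun and Galatolo \cite{BG} found a way around this obstruction. If a tent-like map has a cusp, the functions in the range of its transfer operator vanish at the moving critical value. They then belong to Sobolev spaces in which the motion of that value can be differentiated, and no conjugacy is needed. See \cite{ORR} for random maps with a cusp.

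For holomorphic families the problem is easy on the stability locus, where $\mu_c$ is transported by a holomorphic motion \cite{MSS}. Across the bifurcation locus, the best general results we know are the H\"older continuity of the potential of $\mu_c$ in the parameter (\cite[Chapter VIII]{CG}, \cite[Proposition 1.2]{BB}) and the plurisubharmonicity of averages of plurisubharmonic observables (see \cite[Section 2.5]{DS}). The best studied average, the Lyapunov exponent, is indeed not differentiable: for $z^2+c$ it has a square root singularity at $c=-2$. Its observable $\log|f_c'|$ is singular, however. As far as we know, linear response for smooth observables across the boundary of the Mandelbrot set has remained open.

In this paper we settle the problem for all the unicritical families $z^d+c$. Linear response holds at every parameter when $d\le7$, and fails at an explicit parameter when $d\ge8$. For even $d$ we find the optimal exponent of regularity. We make no assumption on the critical orbit, so the result covers parabolic, Siegel, Cremer and infinitely renormalizable maps, as well as Julia sets of positive area.

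The cusp of \cite{BG} suggests an analogy. The backward dynamics $w\mapsto(w-c)^{1/d}$ has unbounded derivative at the moving critical value $c$. The singularity which its transfer operator creates there is neither a jump nor a spike, but a term vanishing like $|w-c|^{2/d}$. The image of a smooth function therefore keeps two integrable derivatives. The proof has two main steps. First, the critical orbit may be strongly recurrent, and we must show that the singularities do not get worse under iteration. For this we use a variant of the derivative estimates of Levin, Przytycki and Shen \cite{LPS}. Second, in place of the spectral perturbation theory of \cite{BG}, we use plurisubharmonicity to compare a deterministic perturbation with a sequence of independent random ones. This comparison gives the sharp exponent.

Section \ref{Sec2} contains the setting and the main result, Theorem \ref{thm:main}. Its regularity statements are proved in Section \ref{Sec3}. In Section \ref{Sec4} we study the parameter which shows that they are sharp. Section \ref{Sec5} lists some questions left open.

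\section{The unicritical family and statement of the main result}\label{Sec2}

Fix $d\ge2$ and let $f_c(z)=z^d+c$, $c\in\CC$. Let $K_c$ be the set of points with bounded orbit, $J_c=\partial K_c$, and $\MM=\{c:0\in K_c\}$. The bifurcation locus is $\partial\MM$. The Green function and the measure of maximal entropy are
\[
G_c(z)=\lim_{n\to\infty}d^{-n}\log^+|f_c^n(z)|,\qquad \mu_c=\frac1{2\pi}\Delta G_c .
\]
We write $A$ for area and $B(z,r)$ for an open disc. The transfer operator $L_c$, acting on observables, and the operator $P_c$, acting on potentials, are
\[
L_c\varphi(w)=\frac1d\sum_{f_c(z)=w}\varphi(z),\qquad P_cu=\frac1d\,u\circ f_c .
\]
They satisfy $L_c^*\mu_c=\mu_c$ and $P_cG_c=G_c$. Set
\[
\alpha=\frac{\log d}{\log 2d},\qquad \gamma=\frac2d+\alpha,\qquad \Phi(c)=\int|z|^2\dd\mu_c(z).
\]
We always have $\gamma<2$, and $\gamma=3/2$ for $d=2$. The inequality $\gamma>1$ is equivalent to $(2d)^2>2^d$. Hence $\gamma>1$ for $d\le7$, $\gamma=1$ for $d=8$, and $\gamma<1$ for $d\ge9$.

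\begin{theorem}\label{thm:main}
The family $z^d+c$ has linear response at every $c\in\CC$ if and only if $d\le7$. More precisely, let $D\subset\CC$ be any disc.
\begin{enumerate}[\rm(a)]
\item If $d\le7$, the map $c\mapsto G_c\in L^1(D)$ is locally of class $C^{1,\gamma-1}$ on $\CC$. Locally uniformly in $c$,
\begin{equation}\label{eq:resp}
G_{c+\eps}=G_c+2\re\big[\eps\,(I-P_c)^{-1}q_c\big]+O(|\eps|^\gamma)\quad\text{in }L^1(D).
\end{equation}
Here $q_c=P_c(\partial_zG_c)$, and the series $(I-P_c)^{-1}q_c=\sum_{n\ge0}P_c^nq_c$ converges exponentially fast in $L^1(D)$. For every $\varphi\in C^2(\CC)$ the function $c\mapsto\int\varphi\dd\mu_c$ is locally $C^{1,\gamma-1}$. If $\varphi$ has compact support, then
\[
\partial_c\int\varphi\dd\mu_c=\frac1{2\pi}\int\Delta\varphi\cdot(I-P_c)^{-1}q_c\dd A .
\]
\item The map $c\mapsto G_c\in L^1(D)$ has local modulus of continuity $O(|\eps|\log\frac1{|\eps|})$ if $d=8$, and $O(|\eps|^\gamma)$ if $d\ge9$.
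\item If $d\ge8$, there is $c_*\in\partial\MM$ at which $\Phi$ is not differentiable. For every even $d\ge2$, the exponent $\gamma$ cannot be replaced by a larger one, even for the single function $\Phi$.
\end{enumerate}
\end{theorem}

\section{Proof of Theorem \ref{thm:main}}\label{Sec3}

We prove (a) and (b) in three steps. In Subsection \ref{sub:transfer} we bound the singularities of the iterates of $L_c$, uniformly on the bifurcation locus. In Subsection \ref{sub:lap} we deduce a bound on the Laplacian of $\Phi$. In Subsection \ref{sub:resp} we derive the response formula. Part (c) is proved in Section \ref{Sec4}.

\subsection{Uniform Sobolev estimate for the transfer operators}\label{sub:transfer}

\subsubsection{Classical results}
Put $b=2^{1/(d-1)}\in(1,2]$, so that $b^d=2b$ and $db^{d-1}=2d$. Attracting cycles are cycles in $\CC$ and may be superattracting. We use the following facts (see \cite{CG,DS,Ra}).

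\begin{enumerate}
\item[(C1)] The function $(c,z)\mapsto G_c(z)$ is continuous and plurisubharmonic, and it is pluriharmonic where it is positive. We have $K_c=\{G_c=0\}$ and $G_c(z)=\int\log|z-w|\dd\mu_c(w)$. The difference $G_c(z)-\log^+|z|$ is bounded uniformly for bounded $c$. Moreover $\MM\subset\{|c|\le b\}$ and $K_c\subset\{|z|\le\max(b,|c|)\}$.
\item[(C2)] A holomorphic map sending a disc into a relatively compact subset of itself has an attracting fixed point. An attracting cycle of $f_c$ attracts $0$, and there is none if $c\in\partial\MM$.
\item[(C3)] If $B(c',t)\cap\partial\MM=\emptyset$, there are conjugacies $h_c:J_{c'}\to J_c$, $c\in B(c',t)$, with $h_c(z)$ holomorphic in $c$ \cite{MSS}. By uniqueness of the measure of maximal entropy, $\mu_c=(h_c)_*\mu_{c'}$.
\item[(C4)] Let $S_ru(w)$ be the mean of $u$ on the circle $\partial B(w,r)$. If $u$ is continuous and subharmonic, with Riesz measure $\sigma=\Delta u/2\pi$, then
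\[
S_ru(w)-u(w)=\int\log^+\frac r{|w-x|}\dd\sigma(x)\ \ge\ \sigma(B(w,r/2))\log2 .
\]
\end{enumerate}

From now on $D=B(0,R)$ and $|c|\le R-4$. We write $f=f_c$. Since $f^{-1}(B(0,R'))\subset B(0,R')$ for $R'\ge R$, a finite orbit ending in $D$ lies in $D$. Define $c_k=f^k(0)$ and
\[
\delta_n(w)=\min\{1,|w-c_1|,\dots,|w-c_n|\},\qquad \rho_n(w)=\sum_{f^n(z)=w}|(f^n)'(z)|^{-2}.
\]
Thus $\rho_n$ is the density of $f^n_*A$. All inverse branches of $f^n$ are defined on $B(w,\delta_n(w))$, and their images are disjoint. The image of a branch $g$ has area at least $\pi\delta_n(w)^2|g'(w)|^2$. Therefore
\begin{equation}\label{eq:area}
\rho_n(w)\le(R+1)^2\delta_n(w)^{-2},\qquad w\in D.
\end{equation}

\subsubsection{Singularities of the iterated transfer operator}
Let $X\subset\{|c|\le R-4\}$ be a compact set such that no $f_c$ with $c\in X$ has an attracting cycle. In the rest of this subsection $c\in X$, and constants may depend on $d$, $X$ and $R$ but not on $c$. Put
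\[
s=2-\frac2d\in[1,2).
\]

\begin{proposition}\label{prop:transfer}
There are $C>0$ and $\theta\in(0,1)$ such that
\[
d^{-n}\rho_n(w)\le C\theta^n\delta_n(w)^{-s}\qquad\text{for all } c\in X,\ n\ge1,\ w\in D .
\]
\end{proposition}

\begin{remark}
On $D\setminus\{c_1,\dots,c_n\}$ we have $|\Delta L_c^n\varphi|\le d^{-n}\rho_n\sup_D|\Delta\varphi|$. So $\Delta L_c^n\varphi$ tends to zero exponentially in $L^p(D)$ for $p<d/(d-1)$. This estimate plays the part of the uniform spectral gap on $W^{2,1}$ in \cite{BG}. For earlier uses of Sobolev-type spaces for transfer operators in holomorphic dynamics see \cite{MS,DS}.
\end{remark}

The proof needs two lemmas. Let $p(\eta)\in[1,\infty]$ be the infimum of the $n\ge1$ such that $f_c^n(B(0,\eta))$ meets $B(0,\eta)$ for some $c\in X$. Since $X$ is compact and $0$ is not periodic for any $c\in X$, we have $p(\eta)\to\infty$ as $\eta\to0$.

The first lemma is a variant of the estimates in \cite[Section 2]{LPS}; see also \cite{Pr,W}. As in those works, too much contraction would produce an attracting cycle. We give a proof because we need uniformity in $c$.

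\begin{lemma}\label{lem:LPS}
For every $\lambda>1$ there is $C\ge1$ with the following property. If $z_0,\dots,z_n$ is an orbit in $D$ with $n\ge1$ and $m=\min_{k<n}|z_k|>0$, then
\[
|(f^n)'(z_0)|\ge\frac{m^d}{C\lambda^n\,|z_0|\,\max(m,|z_n|)^{d-1}} .
\]
\end{lemma}

\begin{proof}
Choose $a\in(0,\frac12)$ with $(1+a)^{d-1}\le\sqrt\lambda$. Put $v_k=|z_k|$ for $k<n$, and $v_n=\max(m,|z_n|)$. Define radii backwards by
\[
r_n=av_n,\qquad r_k=\min\Big\{av_k,\ \frac{r_{k+1}}{\lambda|f'(z_k)|}\Big\},
\]
and let $B_k=B(z_k,r_k)$. For $k<n$ we have $|f'|\le\sqrt\lambda\,|f'(z_k)|$ on $B_k$. Hence
\begin{equation}\label{eq:incl}
f^{l-k}(B_k)\subset B(z_l,r_l/\sqrt\lambda),\qquad 0\le k<l\le n.
\end{equation}
Let $Q_k=r_{k+1}/(\lambda|f'(z_k)|r_k)\ge1$ and $\mathcal I=\{k<n:Q_k>1\}$. Then $r_k=a|z_k|$ for $k\in\mathcal I$, and
\begin{equation}\label{eq:prod}
\lambda^n|(f^n)'(z_0)|=\frac{r_n}{r_0\prod_{k\in\mathcal I}Q_k}\ge\frac{v_n}{|z_0|\prod_{k\in\mathcal I}Q_k}.
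\end{equation}

We first count $\mathcal I$. Choose $a'>0$ with $a'+a(1+a')/\sqrt\lambda<a$. Suppose that $k<l$ belong to $\mathcal I$ and $|z_l-z_k|\le a'|z_k|$. By \eqref{eq:incl}, $f^{l-k}(B_k)$ is then relatively compact in $B_k$, which (C2) excludes. So the points $z_k$ with $k\in\mathcal I$ and $|z_k|\ge\eta$ are $a'\eta$-separated in $D$. The remaining indices are at least $p(\eta)$ apart. Thus, for every $\eta>0$,
\begin{equation}\label{eq:count}
\#\mathcal I\le C(\lambda,\eta)+n/p(\eta).
\end{equation}

Next we bound $Q_k$. For $-1\le k<n$ let $m_k=\min_{k<l\le n}v_l$. This sequence is nondecreasing, with $m_{-1}=m$ and $m_{n-1}=v_n$. Fix $k\in\mathcal I$, put $t=2\max(m_k,v_k)$, and choose $l>k$ with $v_l=m_k$. We have
\[
f(B(0,t))=B(c,t^d)\subset B(z_{k+1},2t^d).
\]
If $r_{k+1}\ge2t^d$, then $f^{l-k}(B(0,t))\subset B_l\subset B(0,\frac32m_k)$, which (C2) again excludes. Hence $r_{k+1}<2t^d$. With $C_1=2^{d+1}/a$ this gives
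\[
Q_k=\frac{r_{k+1}}{\lambda d\,a\,v_k^d}\le C_1\Big(\frac{\max(m_k,v_k)}{v_k}\Big)^d=C_1\Big(\frac{m_k}{m_{k-1}}\Big)^d .
\]
Consequently $\prod_{k\in\mathcal I}Q_k\le C_1^{\#\mathcal I}(v_n/m)^d$. Choose $\eta$ with $C_1^{1/p(\eta)}\le\lambda$. Then \eqref{eq:prod} and \eqref{eq:count} give the claim with $\lambda^2$ in place of $\lambda$. This suffices, as $\lambda>1$ is arbitrary.
\end{proof}

The second lemma says that all the passages of an orbit near $0$ together cost no more than a single passage, up to a subexponential factor.

\begin{lemma}\label{lem:single}
For every $\lambda>1$ there is $C\ge1$ such that, whenever $n\ge1$ and $w=f^n(z_0)\in D$,
\[
|(f^n)'(z_0)|\ge C^{-1}\lambda^{-n}\delta_n(w)^{1-1/d}.
\]
\end{lemma}

\begin{proof}
We may assume $\delta=\delta_n(w)>0$, so that $z_k=f^k(z_0)\ne0$ for $k<n$. Choose $j<n$ with $|z_j|=m=\min_{k<n}|z_k|$. Let $C$ be the constant of Lemma \ref{lem:LPS}, and fix $\eta\in(0,1)$ with $\lambda^{p(\eta)}\ge C$.

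Let $i_0$ be the first $k\le j$ with $|z_k|<\eta$, or $i_0=j$ if there is none. Lemma \ref{lem:LPS} gives $|(f^{i_0})'(z_0)|\ge C^{-1}\lambda^{-i_0}(\eta/R)^d$. As long as $i_l<j$, let $i_{l+1}$ be the first $k>i_l$ with $|z_k|\le|z_{i_l}|$. This sequence ends at $j$, and each gap $h=i_{l+1}-i_l$ is at least $p(\eta)$. On such a gap Lemma \ref{lem:LPS} gives $|(f^h)'(z_{i_l})|\ge C^{-1}\lambda^{-h}\ge\lambda^{-2h}$. Multiplying,
\begin{equation}\label{eq:before}
|(f^j)'(z_0)|\ge C^{-1}(\eta/R)^d\lambda^{-2n}.
\end{equation}

Now put $Y=|(f^{n-j})'(z_j)|$. Lemma \ref{lem:LPS} gives $Y\ge C^{-1}\lambda^{-n}(m/R)^{d-1}$. The inverse branch of $f^{n-j}$ on $B(w,\delta)$ which sends $w$ to $z_j$ omits $0$, because $c_{n-j}\notin B(w,\delta)$. By Koebe's quarter theorem, $mY\ge\delta/4$. Therefore
\[
Y^d\ge C^{-1}\lambda^{-n}(mY/R)^{d-1}\ge C^{-1}\lambda^{-n}\big(\delta/(4R)\big)^{d-1}.
\]
Together with \eqref{eq:before} this proves the claim with $\lambda^3$ in place of $\lambda$.
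\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:transfer}]
For bounded $n$ the estimate follows from Lemma \ref{lem:single}. So let $n$ be large and $\delta_n(w)>0$. Put $j=\lfloor n/2\rfloor$ and $h=n-j$. Then
\[
\rho_n(w)=\sum_{x\in f^{-h}(w)}\rho_j(x)\,|(f^h)'(x)|^{-2}.
\]
If $\delta_j(x)\ge d^{-j/4}$, then $\rho_j(x)\le Cd^{j/2}$ by \eqref{eq:area}. There are at most $d^h$ such points $x$. By Lemma \ref{lem:single} and $\delta_h\ge\delta_n$, they contribute at most
\begin{equation}\label{eq:good}
Cd^{\,n-j/2}\lambda^{2n}\delta_n(w)^{-s}.
\end{equation}

Every other $x$ lies in one of the $j$ sets $E=f^{-h}(w)\cap B(c_l,d^{-j/4})$, $1\le l\le j$. We count the points of such a set. The map $f$ has Lipschitz constant $\Lambda=dR^{d-1}$ on $D$. Let $i$ be the largest integer with $\Lambda^i\le d^{j/8}$. Then $i\le h$, and $\operatorname{diam}f^k(E)\le2d^{-j/8}$ for $k\le i$.

Fix $\eta$ with $p(\eta)\ge2$. If $f$ is not injective on $f^k(E)$, this set contains two points whose ratio is a nontrivial $d$-th root of unity. For large $n$ it then lies in $B(0,\eta)$. This cannot happen for two consecutive values of $k<i$. Hence
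\[
\#E\le d^{(i+1)/2}\,\#f^i(E)\le d^{(i+1)/2}d^{\,h-i}.
\]
Each $x\in E$ has $d^j$ preimages $z$ under $f^j$, and we apply Lemma \ref{lem:single} to each $(f^n)'(z)$. These points contribute at most
\begin{equation}\label{eq:bad}
Cj\,d^{\,n-i/2}\lambda^{2n}\delta_n(w)^{-s}.
\end{equation}
The ratios $j/n$ and $i/n$ have positive limits which do not depend on $\lambda$. Taking $\lambda$ close to $1$ in \eqref{eq:good} and \eqref{eq:bad} finishes the proof.
\end{proof}

\subsection{The Laplacian in the parameter}\label{sub:lap}

For $w\in D$ one has $\int_D\log|z-w|\dd A(z)=\pi R^2(\log R-\frac12)+\frac\pi2|w|^2$. By (C1), whenever $K_c\subset D$,
\begin{equation}\label{eq:Phi}
\int_DG_c\dd A=\pi R^2\big(\log R-\tfrac12\big)+\frac\pi2\,\Phi(c).
\end{equation}
In particular $\Phi$ is continuous and subharmonic. Let $\nu$ be its Riesz measure.

\begin{proposition}\label{prop:lap}
For every $R_0>0$ there is $C>0$ such that $\nu(B(c,r))\le Cr^\gamma$ whenever $|c|\le R_0$ and $0<r\le R_0$.
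\end{proposition}

We first treat compositions of slightly different maps. Green functions of such compositions were studied in \cite{FS}. The H\"older bound below is the classical argument of \cite[Chapter VIII]{CG}, with attention to the exponent.

\begin{lemma}\label{lem:green}
Let $|c|\le b$, $\tau\in(0,1]$ and $N\ge0$, with $N\tau\le1$. For $|t_1|,\dots,|t_N|\le\tau$ let
\[
V=d^{-N}G_c\circ f_{c+t_N}\circ\dots\circ f_{c+t_1}.
\]
The Riesz measure $\sigma$ of $V$ is a probability measure supported in $\{|x|\le3\}$. For all $a\in\CC$ and $r>0$,
\begin{gather}
\sigma(B(a,r))\le Cr^\alpha,\label{eq:frost}\\
\int\frac{S_rV(w)-V(w)}{|w-a|^s}\dd A(w)\le Cr^\gamma,\label{eq:spike}
\end{gather}
where $C$ depends only on $d$.
\end{lemma}

\begin{proof}
Put $t_k=0$ for $k>N$. Let $V_k=G_c$ for $k\ge N$, and $V_{k-1}=d^{-1}V_k\circ f_{c+t_k}$, so that $V_0=V$. Each $V_k$ is continuous, nonnegative and subharmonic. It is harmonic where it is positive, and equals $\log|w|+o(1)$ at infinity. So it is the logarithmic potential of a probability measure supported in $\{V_k=0\}$.

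Put $\tau_k=\tau$ for $k<N$ and $\tau_k=0$ for $k\ge N$. If $|x|>b+\tau$, then
\[
|f_{c+t_k}(x)|>(b+\tau)^d-b-\tau\ge b+\tau .
\]
By (C1) and downward induction, $\{V_k=0\}\subset\{|x|\le b+\tau_k\}$. In particular $V_k(w)\le\log(|w|+3)$.

Let $V(x)=0$ and $|y-x|\le r\le1$. Let $x_k,y_k$ be the images of $x,y$ under $f_{c+t_k}\circ\dots\circ f_{c+t_1}$. Then $|x_k|\le b+\tau_k$ and $|y_k-x_k|\le e_k$, where
\[
e_0=r,\qquad e_{k+1}=d(b+\tau_k+e_k)^{d-1}e_k .
\]
We have $2d\,e_k\le e_{k+1}\le2d\exp(d(\tau_k+e_k))\,e_k$. Let $n$ be the first index with $e_n\ge1$. Then $\sum_{k<n}(\tau_k+e_k)\le3$, so $1\le e_n\le C(2d)^nr$. Also $e_n\le C$. Hence
\[
V(y)=d^{-n}V_n(y_n)\le Cd^{-n}=C(2d)^{-n\alpha}\le Cr^\alpha .
\]
By (C4), $\sigma(B(x,r/2))\le Cr^\alpha$ for every $x$ in the support of $\sigma$. This implies \eqref{eq:frost}.

Since $s<2$, scaling and H\"older's inequality give
\[
\int\log^+\frac r{|w-x|}\,\frac{\dd A(w)}{|w-a|^s}\le Cr^2\max(r,|x-a|)^{-s}.
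\]
Integrate this in $x$ against $\sigma$, using (C4), \eqref{eq:frost} and $\alpha<1\le s$. The left side of \eqref{eq:spike} is at most $Cr^2\sum_{j\ge0}(2^jr)^{\alpha-s}\le Cr^{2-s+\alpha}=Cr^\gamma$.
\end{proof}

The next lemma compares a perturbation repeated $N$ times with $N$ independent perturbations. Its constant does not depend on $N$.

\begin{lemma}\label{lem:psh}
Let $u$ be continuous and plurisubharmonic on $\CC^N$, and let $r>0$. Let $\bar u$ be the mean of $u$ on the torus $\{|t_k|=2k^2r,\ 1\le k\le N\}$. Then
\[
\frac1{2\pi}\int_0^{2\pi}u(re^{i\vartheta},\dots,re^{i\vartheta})\dd\vartheta-u(0)\le C_0\,(\bar u-u(0)),\qquad C_0=\prod_{k\ge1}\frac{2k^2+1}{2k^2-1}<\infty.
\]
\end{lemma}

\begin{proof}
The function $v(t)=\frac1{2\pi}\int_0^{2\pi}u(e^{i\vartheta}t)\dd\vartheta-u(0)$ is plurisubharmonic and nonnegative. Its mean on the torus is $\bar u-u(0)$. The Poisson kernel of $B(0,2k^2r)$ at the point $r$ is at most $(2k^2+1)/(2k^2-1)$. Applying Poisson's inequality in each variable in turn bounds $v(r,\dots,r)$ as claimed.
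\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lap}]
First let $c\in\partial\MM$. We use Proposition \ref{prop:transfer} with $X=\partial\MM$ and $R=7$. Put $N=\lceil2\log(1/r)/\log d\rceil$ and $r_k=2k^2r$, and let $r$ be so small that $Nr_N\le1$. For $z\in D$ consider the plurisubharmonic function
\[
u_z(t_1,\dots,t_N)=d^{-N}G_c\big(f_{c+t_N}\circ\dots\circ f_{c+t_1}(z)\big).
\]
We have $u_z(0)=G_c(z)$. For $|t|=r$, (C1) gives
\begin{equation}\label{eq:trunc}
|G_{c+t}(z)-u_z(t,\dots,t)|\le d^{-N}\sup_{\CC}|G_{c+t}-G_c|\le Cr^2.
\end{equation}

For $0\le k\le N$ let $U_k$ be the mean of $d^{-(N-k)}G_c\circ f_{c+t_N}\circ\dots\circ f_{c+t_{k+1}}$ over the circles $|t_l|=r_l$, $k<l\le N$. Then $U_0(z)=\bar u_z$, $U_N=G_c$ and $U_{k-1}=P_c(S_{r_k}U_k)$. Since $P_c^NG_c=G_c$, we obtain the telescoping identity
\[
U_0-G_c=\sum_{k=1}^NP_c^kW_k,\qquad W_k=S_{r_k}U_k-U_k\ge0 .
\]
Each $U_k$ is an average of functions to which Lemma \ref{lem:green} applies with $\tau=r_N$. In particular $W_k$ is supported in $D$. The points $c_l$ lie in $D$, so $\delta_k(w)^{-s}\le C\sum_{l\le k}|w-c_l|^{-s}$ on $D$. Proposition \ref{prop:transfer} and \eqref{eq:spike} give
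\[
\int_DP_c^kW_k\dd A\le d^{-k}\int_DW_k\,\rho_k\dd A\le C\theta^kk\,(2k^2r)^\gamma .
\]
Summing over $k$ yields $\int_D(U_0-G_c)\dd A\le Cr^\gamma$. By \eqref{eq:Phi}, \eqref{eq:trunc} and Lemma \ref{lem:psh},
\[
\frac\pi2\big(S_r\Phi(c)-\Phi(c)\big)\le C_0\int_D(U_0-G_c)\dd A+Cr^2\le Cr^\gamma .
\]
By (C4) this proves the proposition for $c\in\partial\MM$ and small $r$. After increasing $C$, it holds for $c\in\partial\MM$ and $r$ in any bounded interval.

Now let $c'\notin\partial\MM$. Let $c''$ be a nearest point of $\partial\MM$, and $t=|c'-c''|$. If $r\ge t$, then $B(c',r)\subset B(c'',2r)$ and we are done. Suppose $r<t$. On $B(c',t)$, (C3) gives
\[
\Phi(c)=\int|h_c|^2\dd\mu_{c'},\qquad\Delta\Phi(c)=4\int|\partial_ch_c|^2\dd\mu_{c'} .
\]
So the density of $\nu$ is subharmonic on $B(c',t)$, and its mean on $B(c',r)$ is nondecreasing in $r$. As $\gamma<2$,
\[
\nu(B(c',r))\le(r/t)^2\,\nu(B(c'',2t))\le Cr^2t^{\gamma-2}\le Cr^\gamma. \qedhere
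\]
\end{proof}

\subsection{Derivation of the response formula}\label{sub:resp}

\begin{proof}[Proof of Theorem \ref{thm:main}, parts {\rm(a)} and {\rm(b)}]
Fix parameter discs $B=B(0,R_0)$ and $B'=B(0,2R_0)$. We may assume that $D=B(0,R)$ with $R\ge4+3R_0$. For $z\in D$ let $\nu_z$ be the Riesz measure of $c\mapsto G_c(z)$. By \eqref{eq:Phi},
\begin{equation}\label{eq:fub}
\int_D\nu_z\dd A(z)=\frac\pi2\,\nu\qquad\text{on }B'.
\end{equation}
The Riesz decomposition on $B'$ reads
\[
G_c(z)=\int_{B'}\log|c-x|\dd\nu_z(x)+H_z(c),
\]
with $H_z$ harmonic. Since $G$ is locally bounded, $\nu_z(B')$ and $\|H_z\|_{L^1(B')}$ are bounded uniformly in $z\in D$. So are the first and second derivatives of $H_z$ on $B$.

Let $c,c+\eps\in B$, with $|\eps|<1/2$. Put $\zeta=\eps/(c-x)$. If $|c-x|\ge2|\eps|$, then
\[
\big|\log|1+\zeta|-\re\zeta\big|\le|\zeta|^2 .
\]
On the remaining region, Proposition \ref{prop:lap} and summation over dyadic annuli around $c$ and $c+\eps$ give
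\begin{equation}\label{eq:near}
\int_{B(c,2|\eps|)}\big|\log|1+\zeta|\big|\dd\nu(x)\le C|\eps|^\gamma .
\end{equation}
By \eqref{eq:fub},
\[
\|G_{c+\eps}-G_c\|_{L^1(D)}\le C|\eps|+C|\eps|^\gamma+C\int_{B'\setminus B(c,2|\eps|)}\frac{|\eps|}{|c-x|}\dd\nu(x).
\]
Another dyadic summation proves (b).

From now on $d\le7$, so $1<\gamma<2$. By \eqref{eq:fub} and Proposition \ref{prop:lap},
\[
Y_c(z)=\frac12\int_{B'}\frac{\dd\nu_z(x)}{c-x}+\partial_cH_z(c)
\]
defines an element of $L^1(D)$. In the same way,
\[
\int_{B(c,2|\eps|)}|\zeta|\dd\nu+\int_{B'\setminus B(c,2|\eps|)}|\zeta|^2\dd\nu\le C|\eps|^\gamma .
\]
Together with \eqref{eq:near} this gives, uniformly on $B$,
\begin{equation}\label{eq:taylor}
\|G_{c+\eps}-G_c-2\re(\eps Y_c)\|_{L^1(D)}\le C|\eps|^\gamma .
\end{equation}
Apply \eqref{eq:taylor} to the three increments between $c$, $c+\eps$ and $c+\eps+\eps'$, for $\eps'=|\eps|$ and $\eps'=i|\eps|$. This yields $\|Y_{c+\eps}-Y_c\|_{L^1(D)}\le C|\eps|^{\gamma-1}$. So $c\mapsto G_c$ is locally $C^{1,\gamma-1}$.

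Next we identify $Y_c$. If $z\notin K_c$, then $G$ is smooth near $(c,z)$. Hence $Y_c=\partial_cG_c$ almost everywhere outside $K_c$. Differentiating $G_c=P_cG_c$ there gives $\partial_cG_c=q_c+P_c(\partial_cG_c)$. By (C1) the function $\partial_cG_c$ is bounded near $z=\infty$. So $P_c^n(\partial_cG_c)(z)\to0$, and
\begin{equation}\label{eq:series}
Y_c=\sum_{n\ge0}P_c^nq_c=\sum_{n\ge1}d^{-n}(\partial_zG_c)\circ f_c^n
\end{equation}
almost everywhere outside $K_c$. On $K_c$ we have $G_{c+\eps}\ge0=G_c$ for all $\eps$, so \eqref{eq:taylor} forces $Y_c=0$ almost everywhere on $K_c$. The gradient of $G_c\in W^{1,1}_{\rm loc}$ also vanishes almost everywhere on the level set $K_c$. Thus \eqref{eq:series} holds almost everywhere in $D$.

We now check that the series converges exponentially in $L^1(D)$. The function $\partial_zG_c$ is locally integrable, and it is bounded outside any neighbourhood of $J_c$. Suppose first that $c\notin\MM$ or that $f_c$ has an attracting cycle. Then the critical orbit stays away from $J_c$. By \eqref{eq:area} the functions $\rho_n$ are uniformly bounded near $J_c$, so the $n$-th term has norm $O(d^{-n})$.

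In the remaining case $|c|\le b$, and Proposition \ref{prop:transfer} applies with $X=\{c\}$. Since $\gamma>1$, we can choose $s'$ with $s<s'<1+\alpha$. Use (C1) and \eqref{eq:frost} with $N=0$. Uniformly in $a\in D$,
\[
\int_D\frac{|\partial_zG_c(w)|}{|w-a|^{s}}\dd A(w)\le C\iint\frac{\dd A(w)\dd\mu_c(x)}{|w-x|\,|w-a|^{s'}}\le C\int\frac{\dd\mu_c(x)}{|x-a|^{s'-1}}\le C .
\]
So the $n$-th term has norm $O(d^{-n}+n\theta^n)$. This proves \eqref{eq:resp}.

Finally, let $\varphi\in C^2(\CC)$. Multiplying by a cutoff, we may assume that $\varphi$ has compact support in $D$ without changing $\int\varphi\dd\mu_c$ for $c\in B$. Then $\int\varphi\dd\mu_c=\frac1{2\pi}\int_DG_c\,\Delta\varphi\dd A$ is a bounded linear functional of $G_c\in L^1(D)$. The remaining claims of (a) follow.
\end{proof}

\section{A parameter showing that the result is sharp}\label{Sec4}

We now prove Theorem \ref{thm:main}(c). Let $\omega=-1$ if $d$ is even, and $\omega=-e^{i\pi/d}$ if $d$ is odd. Then $\omega^d=1$. The number $\kappa=|\omega-1|$ equals $2$ in the first case and $2\cos\frac{\pi}{2d}$ in the second. Choose $c_*$ with
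\[
c_*^{d-1}=\omega-1 .
\]
For $d=2$ this is the tip $c_*=-2$ of the Mandelbrot set. The point $\beta=f_{c_*}(c_*)=\omega c_*$ is fixed. Its multiplier $\xi=d\beta^{d-1}$ has modulus $d\kappa\ge4$. Put
\[
\gamma_*=\frac2d+\frac{\log d}{\log(d\kappa)} .
\]
The next lemma uses the rescaling at a Misiurewicz parameter familiar from \cite{T}.

\begin{lemma}\label{lem:lower}
There is $C>0$ such that $S_r\Phi(c_*)-\Phi(c_*)\ge C^{-1}r^{\gamma_*}$ for $r=|\xi|^{-n}$ and all large $n$.
\end{lemma}

\begin{proof}
For $c$ near $c_*$ let $\beta(c)$ be the continuation of $\beta$, and $\xi(c)$ its multiplier. Let $\psi_c$ be the Poincar\'e function of this fixed point. It is entire, depends holomorphically on $c$, and satisfies
\[
\psi_c(0)=\beta(c),\qquad\psi_c'(0)=1,\qquad f_c(\psi_c(\zeta))=\psi_c(\xi(c)\zeta).
\]
The function $g=G_{c_*}\circ\psi_{c_*}$ is continuous, subharmonic and nonnegative, with $g(0)=0$ and $g(\xi\zeta)=d\cdot g(\zeta)$. It is not identically zero, since $\psi_{c_*}$ is unbounded. By the functional equation it does not vanish identically on any disc centred at $0$. By the maximum principle, its mean on every circle centred at $0$ is positive.

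Let $a$ be the derivative of $c\mapsto f_c(c)-\beta(c)$ at $c_*$, and put $a'=d\,c_*^{d-1}$. Then $a=a'+1-(1-\xi)^{-1}$. Since $|a'|=|\xi|\ge4$, we have $a\ne0$. By continuity there is $\eta\in(0,1)$ such that
\begin{equation}\label{eq:pos}
\frac1{2\pi}\int_0^{2\pi}g(ae^{i\vartheta}+a'y)\dd\vartheta-g(a'y)\ge2\eta\qquad\text{for }|y|\le\eta .
\end{equation}

Let $c=c_*+\xi^{-n}t$ and $z^d=\xi^{-n}y$, with $|t|,|y|\le1$. Then
\[
f_c^2(z)=\beta(c)+\xi^{-n}(at+a'y)+O(|\xi|^{-2n}),\qquad(\xi(c)/\xi)^n\to1 .
\]
Hence $f_c^{n+2}(z)\to\psi_{c_*}(at+a'y)$, and $d^{n+2}G_c(z)\to g(at+a'y)$, uniformly in $t$ and $y$. Let $r=|\xi|^{-n}$ with $n$ large. By \eqref{eq:pos},
\[
\frac1{2\pi}\int_0^{2\pi}G_{c_*+re^{i\vartheta}}(z)\dd\vartheta-G_{c_*}(z)\ge\eta\,d^{-n-2}\qquad\text{for }|z|^d\le\eta r .
\]
The left side is nonnegative for every $z$. Integrating over $D$ and using \eqref{eq:Phi},
\[
S_r\Phi(c_*)-\Phi(c_*)\ge2\eta\,d^{-n-2}(\eta r)^{2/d}=C^{-1}r^{\gamma_*}. \qedhere
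\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}{\rm(c)}]
Since $\gamma_*<2$ and $\Phi$ is smooth outside $\partial\MM$ by (C3), Lemma \ref{lem:lower} shows that $c_*\in\partial\MM$.

If $d$ is even, then $\gamma_*=\gamma$. Regularity of order $\gamma'\in(\gamma,2)$ would give $S_r\Phi(c_*)-\Phi(c_*)=O(r^{\gamma'})$, because linear terms have mean zero on circles. This contradicts Lemma \ref{lem:lower}.

In the same way, differentiability at $c_*$ would give $S_r\Phi(c_*)-\Phi(c_*)=o(r)$. This is impossible if $\gamma_*\le1$, that is, if $d^2\le\kappa^{d-2}$. For $d=8$ both sides equal $64$. For $d\ge9$ we have $\kappa\ge2\cos\frac\pi{18}>1.9$. Now $1.9^7>81$, and $(d+1)^2/d^2<1.9$ for $d\ge9$. So $d^2<1.9^{d-2}$ for all $d\ge9$. Thus linear response fails at $c_*$ for every $d\ge8$.
\end{proof}

\section{Concluding remarks}\label{Sec5}

The two terms of $\gamma$ have different origins. The term $2/d$ is the order of the cusp which the transfer operator creates at the critical value. The term $\alpha$ bounds the concentration of $\mu_c$ near that value. Linear response holds throughout the parameter plane when their sum exceeds $1$, however recurrent the critical point may be. For odd $d$ we have only shown that the optimal exponent lies between $\gamma$ and $\gamma_*$.

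For polynomials or rational maps with several critical points, one critical orbit can hit or closely approach another critical point. Local degrees can then multiply, so Lemma \ref{lem:single} has no direct analogue. We do not know whether linear response holds at every cubic polynomial. It would also be interesting to treat complex H\'enon maps, where tangencies take the place of critical points. Lemma \ref{lem:psh} uses no dynamics and is available in these settings.

\end{document}
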